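\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{question}[theo]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Ext}{{\rm Ext}}

\title{The integral Hodge conjecture for hyper-K\"ahler fourfolds and generalized Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide the integral Hodge conjecture for very general polarized hyper-K\"ahler fourfolds of the two known deformation types. For the generalized Kummer type it is false in degree $4$, whatever the polarization. The same holds in the middle degree in dimension $2n$, when $n+1\geq 3$ is a prime power. For the $K3^{[2]}$ type it is true, and more generally it holds whenever the transcendental Hodge structure has only scalar self-adjoint endomorphisms.
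\end{abstract}

\section{Introduction}

This paper is concerned with integral Hodge classes on projective hyper-K\"ahler manifolds. An integral cohomology class will be called algebraic if it is an {\it integral} combination of classes of subvarieties. Beauville \cite{beauville} constructed two deformation types in each dimension $2n\geq4$. They are those of the Hilbert scheme $S^{[n]}$ of a $K3$ surface and of the generalized Kummer variety $K_n(A)\subset A^{[n+1]}$ of an abelian surface, and we call them the $K3^{[n]}$ type and the ${\rm Kum}_n$ type. For curve classes, the situation is described by the following result of Mongardi and Ottem.

\begin{theo}\label{theoMO} {\rm \cite{MO}} On a projective manifold of $K3^{[n]}$ or ${\rm Kum}_n$ type, integral Hodge classes of degree $4n-2$ are algebraic.
\end{theo}

Together with the Lefschetz theorem on $(1,1)$-classes, this leaves only one degree to be considered when $n=2$.

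\begin{question}\label{question} Are integral Hodge classes of degree $4$ on a projective hyper-K\"ahler fourfold algebraic?
\end{question}

With rational coefficients, the answer is positive for the ${\rm Kum}_2$ type by Floccari and Varesco \cite{FV} (see \cite{FF}, \cite{WW} for higher dimensions). With integral coefficients, the results we know of concern the $K3^{[2]}$ type. Shen \cite{shen} and Novario \cite{novario} studied the lattice of Hodge classes, respectively for very general polarized fourfolds, including the variety of lines of a cubic, and for Hilbert squares. The bundles of Markman \cite{markmanBB} and O'Grady \cite{ogrady} provide algebraic classes on deformations.

Our first result answers Question \ref{question} negatively.

\begin{theo}\label{theokummer} Let $n\geq2$ be such that $n+1$ is a power of a prime $p$. Let $X$ be one of the following varieties:

(i) $K_n(E\times E)$, where $E$ is an elliptic curve with transcendental $j$-invariant;

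(ii) a very general member of any component of the moduli space of polarized manifolds of ${\rm Kum}_n$ type.

\noindent Then there is a Hodge class $\alpha\in H^{2n}(X,\Z)$ such that $m\alpha$ is not algebraic for any integer $m$ prime to $p$.
\end{theo}

\begin{rema}{\rm In case (i), a nonzero multiple of $\alpha$ is algebraic. Thus every prime occurs as the order of an element in the group of integral Hodge classes modulo algebraic classes of some hyper-K\"ahler variety. For fourfolds we have $p=3$, and $\alpha$ is not a torsion class, as the cohomology is then torsion free \cite{KM}.}
\end{rema}

The class $\alpha$ has a simple description. If $A$ contains an elliptic curve, $K_n(A)$ contains a Lagrangian $\mathbb{P}^n$. The difference between its class and that of its translate by a point of order $p$ remains a Hodge class on all deformations, and $\alpha$ is such a difference. For $n=2$ these classes come from the work of Hassett and Tschinkel \cite{HT}, and they enter the integral basis found by Kapfer and Menet \cite{KM}. In order to see that $\alpha$ is not algebraic, we let $A$ degenerate to $(\C^*)^2$. We then map to $K_n(A)$ a compact manifold of real dimension $2n+1$ on which $\alpha$ has order $p$, and whose image avoids a given cycle.

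\begin{rema}{\rm The idea of detecting torsion classes on small Zariski open sets by degenerating elliptic curves goes back to Gabber \cite[Appendix]{CT}. Such degenerations were applied to the integral Hodge conjecture by Benoist and Ottem \cite{BO} and, for quotient varieties, by Diaz \cite{diaz}. The use of maximally degenerate abelian varieties as a test for algebraicity was proposed by Kontsevich (see \cite{zharkov}). Such degenerations also underlie the counterexamples of Engel, de Gaay Fortman and Schreieder \cite{EGFS} on abelian varieties.}
\end{rema}

The other deformation type behaves in the opposite way.

\begin{theo}\label{theok3} Let $X$ be a projective fourfold of $K3^{[2]}$ type. Any class in $H^4(X,\Z)$ which is a rational combination of $c_2(X)$ and of products of divisor classes is algebraic.
\end{theo}

Let $T_X\subset H^2(X,\Q)$ be the orthogonal complement of ${\rm NS}(X)$ for the Beauville--Bogomolov form $q$.

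\begin{coro}\label{corok3} Let $X$ be a projective fourfold of $K3^{[2]}$ type such that every self-adjoint endomorphism of the Hodge structure $T_X$ is a scalar. Then $X$ satisfies the integral Hodge conjecture in all degrees. This applies to the very general member of any component of the moduli space of polarized fourfolds of $K3^{[2]}$ type, for example to very general double EPW sextics.
\end{coro}

\begin{rema}{\rm By \cite{zarhin}, the assumption says that ${\rm End}_{\rm Hdg}(T_X)$ is $\Q$ or an imaginary quadratic field. We do not treat the extra Hodge classes which exist when this field is larger. Neither do we decide the case of the ${\rm Kum}_n$ type when $n+1$ is not a prime power.}
\end{rema}

Theorem \ref{theokummer} is proved in Section \ref{seckummer}. Theorem \ref{theok3} is proved in Section \ref{seck3}, where the cycles we need are obtained from Markman's sheaf and by deforming a semiregular sheaf of rank $1$.

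\section{Non-algebraic classes on generalized Kummer varieties}\label{seckummer}

Throughout this section, $n\geq 2$ and $n+1$ is a power of $p$. Let $M\subset\Z^{n+1}$ be the kernel of the sum map. For an abelian group $H$, we view $H\otimes M$ as the group of $(n+1)$-tuples of elements of $H$ with sum $0$. We denote by $(H\otimes M)^\circ$ the set of those tuples whose entries are pairwise distinct. The cyclic permutation $\sigma\in\mathfrak{S}_{n+1}$ of order $n+1$ acts on $M$, and $1-\sigma$ is invertible on $M_\R$.

Let $A$ be a complex torus of dimension $2$ and $X=K_n(A)$. The Hilbert--Chow morphism $X\rightarrow (A\otimes M)/\mathfrak{S}_{n+1}$ identifies the open set of reduced subschemes with
$$X^\circ=(A\otimes M)^\circ/\mathfrak{S}_{n+1}.$$
Translation by a point $\zeta\in A[n+1]$ defines an automorphism $t_\zeta$ of $X$.

\subsection{Construction of the Hodge classes}

We denote by $\Pi(A)\subset H^{2n}(X,\Z)$ the subgroup generated by the classes
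$$\gamma-t_{\zeta*}\gamma,\qquad \gamma\in H^{2n}(X,\Z),\ \zeta\in A[p].$$
These subgroups form a local system in any family of tori.

\begin{lemm}\label{lehodge} Let $A$ be an abelian surface. Any element of $\Pi(A)$ has a nonzero multiple which is algebraic. It remains a Hodge class under parallel transport in any smooth family of hyper-K\"ahler manifolds containing $X$.
\end{lemm}

\begin{proof} For a partition $\lambda=(\lambda_1,\ldots,\lambda_l)$ of $n+1$, let
$$B_\lambda=\{(a_1,\ldots,a_l)\in A^l,\ \textstyle\sum_i\lambda_ia_i=0\}.$$
Let $\Theta_\lambda\subset B_\lambda\times X$ be the set of pairs $((a_i),\xi)$ such that the $0$-cycle of $\xi$ is $\sum_i\lambda_i[a_i]$. By \cite{GS}, \cite{dCM}, $H^*(X,\Q)$ is the sum of the subspaces $\Theta_{\lambda*}H^*(B_\lambda,\Q)$. These correspondences commute with translation by $\zeta\in A[p]$, which acts on $B_\lambda$ by adding $(\zeta,\ldots,\zeta)$.

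Suppose $l\geq2$, and let $d$ be the greatest common divisor of the $\lambda_i$. Then $d$ is a proper divisor of $n+1$, so $p$ divides $(n+1)/d$. Hence $(\zeta,\ldots,\zeta)$ lies in the subgroup of $B_\lambda$ defined by $\sum_i(\lambda_i/d)a_i=0$. This subgroup is connected, so the translation acts trivially on $H^*(B_\lambda,\Q)$.

It follows that $1-t_{\zeta*}$ maps $H^*(X,\Q)$ into the summand given by $\lambda=(n+1)$. This summand is spanned by the classes of the $n$-dimensional varieties of subschemes supported at one point of $A[n+1]$, which proves the first statement.

As $n\geq2$, we also find that $t_\zeta$ acts trivially on $H^2(X,\Q)$. The groups of automorphisms acting trivially on $H^2$ form a local system in any smooth family of hyper-K\"ahler manifolds \cite[Theorem 2.1]{HT}. Over the universal cover of the base, the image of $1-t_{\zeta*}$ is thus a subvariation of Hodge structure. It is of type $(n,n)$ at one point, hence at every point.
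\end{proof}

Let now $\Sigma\subset A$ be a {\it real} subtorus of dimension $2$, that is, a closed connected subgroup of real dimension $2$. Then
$$P_\Sigma^\circ:=(\Sigma\otimes M)^\circ/\mathfrak{S}_{n+1}$$
is a closed real submanifold of $X^\circ$ of codimension $2n$.

\begin{lemm}\label{legamma} The manifold $P^\circ_\Sigma$ has an orientation for which its class in $H^{2n}(X^\circ,\Z)$ is the restriction of a class $\gamma_\Sigma\in H^{2n}(X,\Z)$.
\end{lemm}

\begin{proof} If $\Sigma$ is an elliptic curve, we take for $\gamma_\Sigma$ the class of the linear system $|(n+1)[0]|\cong\mathbb{P}^n$ on $\Sigma$, which is a complex submanifold of $X$.

In general, the translation invariant complex structures on the oriented real torus $A$ form a connected complex manifold, and $\Sigma$ is an elliptic curve for one of them. The corresponding generalized Kummer manifolds form a smooth proper family. The pair $(X^\circ,P_\Sigma^\circ)$ depends only on the real torus, and parallel transport commutes with restriction to $X^\circ$. We thus obtain $\gamma_\Sigma$ by transporting the class of $\mathbb{P}^n$.
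\end{proof}

\subsection{Restriction to a mapping torus}

Assume that $A=\Sigma'\times\Sigma$ is written as a product of two real subtori of dimension $2$. Let $T=\Sigma'\otimes M$, so that $A\otimes M=T\times(\Sigma\otimes M)$. A path
$$c:[0,1]\rightarrow(\Sigma\otimes M)^\circ$$
will be called {\it admissible} if $c(1)=\sigma c(0)$. Let $N$ be the quotient of $T\times[0,1]$ by the relation $(z,0)\sim(\sigma z,1)$. It is a compact manifold of dimension $2n+1$, and it is orientable since $\sigma$ has determinant $1$ on $\R^2\otimes M$. An admissible path defines a map
$$f_c:N\rightarrow X^\circ,\qquad (z,u)\mapsto (z,c(u))\ {\rm mod}\ \mathfrak{S}_{n+1}.$$

\begin{lemm}\label{letorus} Let $\zeta\in\Sigma'$ be of order $p$. For any admissible path $c$, the class $f_c^*(\gamma_\Sigma-t_{\zeta*}\gamma_\Sigma)$ has order exactly $p$ in $H^{2n}(N,\Z)$.
\end{lemm}

\begin{proof} After a homotopy of $c$, we can assume that $f_c$ is smooth. Each fixed point $z\in T^\sigma$ gives an oriented circle $\ell_z\subset N$, namely the image of $\{z\}\times[0,1]$. Let $z_\zeta=(\zeta,\ldots,\zeta)\in T^\sigma$.

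The inverse images of $P_\Sigma^\circ$ and $t_\zeta(P_\Sigma^\circ)$ in $(A\otimes M)^\circ$ are the fibers over $0$ and $z_\zeta$ of the projection to $T$, and their coorientations correspond under translation. So $f_c$ is transverse to these two submanifolds, with inverse images $\ell_0$ and $\ell_{z_\zeta}$. Our class is therefore Poincar\'e dual to $\pm([\ell_0]-[\ell_{z_\zeta}])$.

Write $T=L_\R/L$, with $L\cong\Z^2\otimes M$. The Wang sequence gives
$$H_1(N,\Z)=\Z[\ell_0]\oplus L/(1-\sigma)L.$$
Let $z\in T^\sigma$, and let $\tilde z\in L_\R$ be a lift of $z$. Consider the product by $[0,1]$ of the segment joining $0$ to $\tilde z$. Its boundary gives the relation
$$[\ell_z]-[\ell_0]=\pm(1-\sigma)\tilde z\quad{\rm in}\ L/(1-\sigma)L.$$
As $1-\sigma$ is invertible on $L_\R$, the map $z\mapsto(1-\sigma)\tilde z$ is an isomorphism from $T^\sigma$ to $L/(1-\sigma)L$. The lemma follows since $z_\zeta$ has order $p$.
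\end{proof}

We next need to keep $f_c(N)$ away from a given subvariety. Let $\overline C$ be a smooth connected projective curve and $\lambda$ a nonconstant rational function on it. Let $C\subset\overline C$ be a nonempty Zariski open set on which $\lambda\neq0,1,\infty$. For $s\in C$, let $E_s$ be the elliptic curve
\begin{equation}\label{eqlegendre} y^2=x(x-1)(x-\lambda(s)),
\end{equation}
and let $\mathcal X\rightarrow C$ be the family of the varieties $K_n(E_s\times E_s)$.

\begin{lemm}\label{leavoid} Let $\mathcal Z\subset\mathcal X$ be a closed algebraic subset whose irreducible components have dimension $n+1$ and dominate $C$. There exist a point $s\in C$, a decomposition $E_s\times E_s=\Sigma'\times\Sigma$ and an admissible path $c$ such that $f_c(N)\cap\mathcal Z_s=\emptyset$.
\end{lemm}

We first explain how this gives the first part of the theorem.

\begin{proof}[Proof of Theorem \ref{theokummer}(i)] By Lemma \ref{lehodge}, it is enough to find $\alpha$ in $\Pi(E\times E)$. Suppose there is no such class. As $\Pi(E\times E)$ is finitely generated, there are then an integer $m$ prime to $p$ and $n$-dimensional subvarieties $Z_1,\ldots,Z_r$ of $X$ such that
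\begin{equation}\label{eqspan} m\,\Pi(E\times E)\subset\sum_i\Z[Z_i].
\end{equation}
Write $E$ in Legendre form, with transcendental parameter $\lambda_0$. Moving each $Z_i$ in its Hilbert scheme, we can assume that the $Z_i$ are defined over a finite extension of $\overline{\Q}(\lambda_0)$. This extension is the function field of a curve $\overline C$. For a suitable $C$, the $Z_i$ are then the fibers, at one complex point of $C$, of subvarieties $\mathcal Z_i\subset\mathcal X$ which are flat over $C$. Both sides of (\ref{eqspan}) are preserved by parallel transport, so (\ref{eqspan}) holds in every fiber of $\mathcal X\rightarrow C$.

Apply Lemma \ref{leavoid} to the union of the $\mathcal Z_i$. In the fiber $\mathcal X_s$ so obtained, we have $f_c^*[\mathcal Z_{i,s}]=0$ for all $i$, hence $m f_c^*\Pi(E_s\times E_s)=0$. This contradicts Lemma \ref{letorus}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{leavoid}] Let $o\in\overline C$ be a zero of $\lambda$. The cubic (\ref{eqlegendre}) is nodal at $s=o$. The smooth loci of these cubics form a smooth group scheme $\mathcal E$ over $C\cup\{o\}$, with fiber $\C^*$ at $o$.

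Over a small disc $\Delta$ centered at $o$, we have the Tate uniformization. This is a holomorphic map
\begin{equation}\label{eqtate}\C^*\times\Delta\rightarrow\mathcal E_{|\Delta}
\end{equation}
over $\Delta$, which is the identity over $o$ and induces group isomorphisms $\C^*/w(s)^{\Z}\cong E_s$ for $s\neq o$. Here $w$ is a holomorphic function on $\Delta$ which vanishes only at $o$.

Let $\mathcal B$ be the group scheme over $C\cup\{o\}$ with fibers $(\mathcal E_s\times\mathcal E_s)\otimes M$. Its fiber at $o$ is the algebraic torus $\mathbb T=(\C^*)^2\otimes M$, of dimension $2n$. Take the inverse image in $\mathcal B_{|C}$ of the part of $\mathcal Z$ which consists of reduced subschemes, and let $\mathcal W$ be its Zariski closure in $\mathcal B$. The components of $\mathcal W$ have dimension $n+1$ and dominate the base. Hence $\mathcal W_o\subset\mathbb T$ is an algebraic subset of dimension at most $n$.

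Consider the proper map
$${\rm Log}:\mathbb T\rightarrow\R^2\otimes M$$
induced by $z\mapsto\log|z|$. By the theorem of Bergman \cite{bergman} (see also \cite{BG}), the limit directions at infinity of ${\rm Log}(\mathcal W_o)$ lie in a finite union of linear subspaces of dimension at most $n$. These subspaces have codimension at least $n\geq2$. The complement of $(\R^2\otimes M)^\circ$ is also a finite union of linear subspaces of codimension $2$.

The complement of all these subspaces is thus open, dense and connected. So it contains a path $c_0$ with $c_0(1)=\sigma c_0(0)$. The directions of the points of $c_0$ form a compact set containing no limit direction of ${\rm Log}(\mathcal W_o)$. After multiplying $c_0$ by a large real number, we can therefore assume that the compact set
$$K={\rm Log}^{-1}(c_0([0,1]))\subset\mathbb T$$
does not meet $\mathcal W_o$.

The map (\ref{eqtate}) induces a continuous map $\mathbb T\times\Delta\rightarrow\mathcal B$. The inverse image of $\mathcal W$ is closed and disjoint from $K\times\{o\}$, hence it is disjoint from $K\times\{s\}$ for $s$ close to $o$. Since $w$ is an open map, we can take such an $s$ with $w(s)$ real, positive and arbitrarily small. Polar coordinates then give
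$$E_s\times E_s=\Sigma'\times\Sigma,\qquad \Sigma'=(S^1)^2,\quad\Sigma=\R^2/(\log w(s))\Z^2.$$
Let $c$ be the image of $c_0$ in $\Sigma\otimes M$. The differences between the entries of $c_0(u)$ are nonzero and bounded independently of $u$, so they remain nonzero in $\Sigma$ when $w(s)$ is small. Thus $c$ is admissible. The image of $K\times\{s\}$ in $\mathcal B_s$ is $T\times c([0,1])$. As it does not meet $\mathcal W$, we get $f_c(N)\cap\mathcal Z_s=\emptyset$.
\end{proof}

\begin{rema}{\rm For $n=1$ the set ${\rm Log}(\mathcal W_o)$ can disconnect $\R^2$, and the path $c_0$ need not exist. This agrees with the Lefschetz theorem on the Kummer surface.}
\end{rema}

\subsection{Polarized deformations}

We will use the following standard fact, here and in Section \ref{seck3}.

\begin{lemm}\label{lespec} (i) Let $\mathcal Y\rightarrow D$ be a smooth proper family of K\"ahler manifolds over a connected and simply connected complex manifold. Let $\beta$ be a flat integral cohomology class on the fibers. The set of points of $D$ where $\beta$ is the class of an analytic cycle is a countable union of closed analytic subsets.

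(ii) In a smooth projective family over a smooth connected quasi-projective base, the parallel transport along any path of an algebraic class on a very general fiber is algebraic.
\end{lemm}

\begin{proof} Locally on $D$, choose a Hermitian metric on $\mathcal Y$ which is K\"ahler on the fibers. The effective cycles in the fibers which have a given flat class $\gamma$ have locally bounded volume. The space of these cycles is thus proper over $D$ (see \cite{lieberman}, \cite{fujiki}), and its image $D_\gamma$ is a closed analytic subset. The set in (i) is the union over $\gamma$ of the sets $D_\gamma\cap D_{\beta+\gamma}$.

For (ii), the relative Hilbert scheme has countably many components, so a subvariety of a very general fiber deforms to all nearby fibers. We then apply (i) and Baire's theorem on the universal cover of the base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theokummer}(ii)] Let $(Y,h)$ belong to the given component $\mathcal M$. Choose a parallel transport operator
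$$H^2(Y,\Z)\cong H^2(K_n(A),\Z)=H^2(A,\Z)\oplus\Z\delta,$$
where $q(\delta)=-2(n+1)$. It sends $h$ to a class $h_0=l+k\delta$, and $l^2>0$ since $q(h)>0$.

View $l$ as an alternating form on $H_1(A,\Z)$ and put it in Frobenius normal form. This splits the real torus $A$ as a product of two tori of dimension $2$, each oriented by $l$. The product orientation is the complex one because $l^2>0$. We can thus deform the complex structure of $A$ until $A=E\times E$, with $E$ as in (i) and $l$ a product polarization. The class $h_0$ then lies in the positive cone of $X_0=K_n(E\times E)$, since $q(h_0)>0$, $q(h_0,l)>0$, and $l$ is nef on $X_0$.

Let $\alpha\in\Pi(E\times E)$ be the class found in (i), and let $D$ be a small ball in the local deformation space of the pair $(X_0,h_0)$. By Lemma \ref{lespec}(i), no multiple $m\alpha$ with $m$ prime to $p$ is the class of an analytic cycle on a very general fiber $X_s$, $s\in D$.

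Such a fiber has Picard number $1$. It is projective by Huybrechts' criterion \cite{huybrechts}, and $h_0$ is ample on it. Two polarized hyper-K\"ahler manifolds whose polarizations correspond under a parallel transport operator are deformation equivalent as polarized manifolds \cite[Section 7]{markmansurvey}. Hence $(X_s,h_0)$ belongs to $\mathcal M$.

We finally transport $\alpha$ from $X_s$ to a very general member $X$ of $\mathcal M$, inside a projective family. The resulting class is a Hodge class by Lemma \ref{lehodge}. By Lemma \ref{lespec}(ii), none of its multiples prime to $p$ is algebraic.
\end{proof}

\section{Degree $4$ classes on fourfolds of $K3^{[2]}$ type}\label{seck3}

Let $X$ be of $K3^{[2]}$ type, and let $H=H^2(X,\Z)$. By parallel transport from a Hilbert square we write $H=\Lambda\oplus\Z\delta$, where $\Lambda$ is even and unimodular and $q(\delta)=-2$. We recall the following facts (see \cite{BNS}, \cite{shen}).

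The cup-product identifies $\Sym^2H_\Q$ with $H^4(X,\Q)$. If $q^\vee\in\Sym^2H_\Q$ is the dual of the form $q$, then
$$\bar c:=\tfrac13c_2(X)=\tfrac25q^\vee.$$
The group $H^4(X,\Z)$ is torsion free. It is generated by the group $\Sym^2H$ of integral combinations of products of elements of $H$, by the classes $\frac12b(b-\delta)$ for $b\in\Lambda$, and by $\frac18(\delta^2+\bar c)$.

For $h\in\delta+2H$, we set
$$v_h=\tfrac18(h^2+\bar c).$$
The condition on $h$ says that $q(h,H)\subset2\Z$ and $h\notin2H$, so it does not depend on the choice of $\delta$. For $x\in H$ we have
\begin{equation}\label{eqvh} v_{h-2x}-v_h=\tfrac12x(x-h),
\end{equation}
which shows that all the $v_h$ are integral. Theorem \ref{theok3} is the conjunction of the next two propositions.

\begin{prop}\label{prolattice} Let $X$ be projective and $N={\rm NS}(X)$. The group $H^4(X,\Z)\cap(\Sym^2N_\Q+\Q\bar c)$ is generated by $\Sym^2N$, by $\bar c$, and by the classes $v_h$ with $h\in N\cap(\delta+2H)$.
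\end{prop}

\begin{prop}\label{proalg} Let $X$ be projective. The class $\bar c$ is algebraic, and so is $v_h$ for any $h\in{\rm NS}(X)\cap(\delta+2H)$.
\end{prop}

\begin{proof}[Proof of Corollary \ref{corok3}] We have
$$H^4(X,\Q)=\Sym^2N_\Q\oplus(N_\Q\otimes T_X)\oplus\Sym^2T_X.$$
The second summand contains no nonzero Hodge class. The Hodge classes in the third correspond to the self-adjoint endomorphisms of the Hodge structure $T_X$, so they are proportional to the component of $q^\vee$. Hence Theorem \ref{theok3} applies to all integral Hodge classes of degree $4$, and Theorem \ref{theoMO} takes care of degree $6$. For a very general polarized $X$, one has ${\rm End}_{\rm Hdg}(T_X)=\Q$.
\end{proof}

\subsection{Generators for the integral classes}

\begin{proof}[Proof of Proposition \ref{prolattice}] To $\alpha\in\Sym^2H_\Q$ we associate, linearly in $\alpha$, a quadratic form $u\mapsto\alpha(u)$ on $H_\Q$ and an endomorphism $B_\alpha$ of $H_\Q$, by the rules
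$$(xy)(u)=q(x,u)q(y,u),\qquad B_{xy}(u)=q(x,u)y+q(y,u)x.$$
Thus $\bar c(u)=\frac25q(u)$ and $B_{\bar c}=\frac45{\rm Id}$. Let $q_\Lambda^\vee$ be the dual of $q_{|\Lambda}$. Then $\frac12q_\Lambda^\vee\in\Sym^2\Lambda$, since $\Lambda$ is even and unimodular, and we have
\begin{equation}\label{eqfive} 5\bar c=2q_\Lambda^\vee-\delta^2,\qquad 10v_\delta=\tfrac12q_\Lambda^\vee+\delta^2 .
\end{equation}
Let $H^*=\Lambda\oplus\Z\frac\delta2$ be the dual lattice and $U=N^\perp\cap H^*$. The lattice $U$ is primitive in $H^*$ and has rank at least $2$. As $N$ is primitive in $H$, an element $x\in H$ lies in $N+2H$ if and only if $q(x,U)\subset2\Z$. For the same reason, $\Sym^2H\cap\Sym^2N_\Q=\Sym^2N$.

Let $\alpha=a\bar c+\nu$ be integral, with $a\in\Q$ and $\nu\in\Sym^2N_\Q$. Since $b\mapsto\frac12b(b-\delta)$ is additive modulo $\Sym^2H$, we can write
\begin{equation}\label{eqalpha}\alpha\equiv\tfrac12b(b-\delta)+\epsilon v_\delta\ \ {\rm mod}\ \Sym^2H,\qquad b\in\Lambda,\ \epsilon\in\Z.
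\end{equation}
Note that $B_\alpha(u)=\frac{4a}5u$ for $u\in U$. It suffices to prove the statement after localizing at each prime $\ell$. From now on, all lattices are tensored with $\Z_{(\ell)}$.

Suppose first that $\ell$ is odd. Subtracting $\frac\epsilon8\bar c$, we can assume that $\alpha\in\Sym^2H$. We now have $H^*=H$, and applying $B_\alpha$ to a primitive vector of $U$ gives $a/5\in\Z_{(\ell)}$. By (\ref{eqfive}), $a\bar c\in\Sym^2H$. Hence $\nu\in\Sym^2N$, as wanted.

Suppose next that $\ell=2$. Write $u\in U$ as $u=u_0+k\frac\delta2$ with $u_0\in\Lambda$, so that $q(\delta,u)=-k$. One computes $B_{v_\delta}(u)=\frac1{10}u_0-\frac k5\delta$, and (\ref{eqalpha}) gives
\begin{equation}\label{eqcong}\tfrac{4a}5\,u\equiv\tfrac12\big(kb+\epsilon u_0+q(b,u)\delta\big)\ \ {\rm mod}\ H .
\end{equation}
By (\ref{eqfive}), both $\bar c$ and $2v_\delta$ now lie in $\Sym^2H$.

\medskip
{\bf Case (i).} {\it There is no element of $N$ in $\delta+2H$.} There is then a vector $u\in U$ with $k$ odd. For this vector, the $\delta$-component of (\ref{eqcong}) shows that $4a\in\Z_{(2)}$. The $\Lambda$-component then gives $kb+\epsilon u_0\in2\Lambda$ for every vector of $U$.

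As $U$ is primitive of rank at least $2$, it contains a vector with $k$ even and $u_0\notin2\Lambda$. So $\epsilon$ is even. Taking $k$ odd, we get $b\in2\Lambda$, and therefore $\alpha\in\Sym^2H$. In particular,
$$\alpha(u)=\tfrac a5\,(2q(u_0)-k^2)$$
lies in $\Z_{(2)}$ for all $u\in U$. Taking $k$ odd again, we find $a\in\Z_{(2)}$, and it follows that $\nu\in\Sym^2N$.

\medskip
{\bf Case (ii).} {\it There is an element $h$ of $N$ in $\delta+2H$.} Then $k$ is even for all $u\in U$, and $u_0\notin2\Lambda$ when $u$ is primitive. By (\ref{eqcong}), $8a\in\Z_{(2)}$. Subtracting $8a\,v_h$, we can assume that $a=0$.

Now (\ref{eqcong}) says that $\epsilon$ is even and that $q(b,u)$ is even for all $u\in U$. Hence $b\equiv x$ mod $2H$ for some $x\in N$, and $\alpha\equiv\frac12x(x-h)$ mod $\Sym^2H$. By (\ref{eqvh}), the class $\alpha-v_{h-2x}+v_h$ lies in $\Sym^2H\cap\Sym^2N_\Q=\Sym^2N$.
\end{proof}

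\subsection{A semiregular sheaf on the Hilbert square}

It remains to prove Proposition \ref{proalg}. The main step is the following lemma.

\begin{lemm}\label{lesheaf} Let $S$ be a $K3$ surface whose Picard group is generated by an ample class $l$, with $l^2=2m$. Let $X_0=S^{[2]}$ and $h=2l+\delta$. There is a coherent sheaf $G$ on $X_0$, with $c_1(G)=0$ and $c_2(G)=v_h$, which deforms to all small deformations of the pair $(X_0,h)$.
\end{lemm}

\begin{proof}[Proof of Proposition \ref{proalg}] Markman \cite{markmanBB} constructs on $X\times X$ a reflexive twisted sheaf $\mathcal F$ of rank $2$, which is locally free away from the diagonal. He proves that its restriction $\mathcal F_x$ to $\{x\}\times X$ satisfies
$$q^\vee=c_2(X)+2\kappa_2(\mathcal F_x),$$
where $\kappa=\ch\cdot\exp(-c_1/2)$. Since $q^\vee=\frac56c_2(X)$, this gives $\kappa_2(\mathcal F_x)=-\frac14\bar c$. The sheaf $\mathcal{E}nd(\mathcal F)$ is an untwisted coherent sheaf, hence is algebraic. On $X\setminus\{x\}$, its restriction has second Chern class $-4\kappa_2(\mathcal F_x)=\bar c$. Removing a point does not change $H^4$, so $\bar c$ is algebraic.

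We turn to $v_h$. By (\ref{eqvh}), adding to $h$ an element of $4{\rm NS}(X)$ changes $v_h$ by an element of $\Sym^2{\rm NS}(X)$. So we can assume that $h$ is ample. If $h=kh'$ with $h'$ primitive, then $k$ is odd and $v_h-v_{h'}=\frac{k^2-1}8h'^2$. So we can also assume that $h$ is primitive. It is then a polarization of divisibility $2$, and $q(h)=8m-2$ for some $m\geq1$.

The moduli space $\mathcal M$ of polarized fourfolds of $K3^{[2]}$ type with this square and this divisibility is irreducible (see \cite{GHS}, \cite{apostolov}). The class $2l+\delta$ of Lemma \ref{lesheaf} is primitive, with the same square and the same divisibility. As in the proof of Theorem \ref{theokummer}(ii), it is ample on a very general small deformation of the pair, hence on a nonempty open set of such deformations. By Lemma \ref{lesheaf}, $v_h$ is thus algebraic over a nonempty Euclidean open subset of $\mathcal M$. By Lemma \ref{lespec}(ii), it is algebraic on every member of $\mathcal M$.
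\end{proof}

\begin{rema}{\rm When $q(h)\equiv6$ mod $16$, one could use instead O'Grady's modular bundles of rank $4$ \cite{ogrady}, whose second Chern class is $3v_h$. Lemma \ref{lesheaf} also covers $q(h)\equiv14$ mod $16$. Deformations of the functor $\Phi$ used below were studied by Markman and Mehrotra \cite{MM}. Semiregularity was applied to integral Hodge classes in $K3$ categories by Perry \cite{perry}.}
\end{rema}

For the proof of the lemma, we recall two results of Buchweitz and Flenner \cite[Sections 4 and 5]{BF}. A coherent sheaf $G$ on a projective manifold $X_0$ has semiregularity maps
$$\tau_i:\Ext^2(G,G)\rightarrow H^{i+2}(X_0,\Omega^i_{X_0}),$$
where $\tau_0$ is the trace. First, let ${\rm ob}(\xi)\in\Ext^2(G,G)$ be the contraction of $\xi\in H^1(X_0,T_{X_0})$ with the Atiyah class of $G$. Then
\begin{equation}\label{eqBF}\tau_i({\rm ob}(\xi))=\pm\,\xi\lrcorner\,\ch_{i+1}(G).
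\end{equation}
Second, suppose that $(\tau_i)_{i\geq0}$ is injective, that is, $G$ is semiregular. Consider a deformation of $X_0$ over a smooth germ along which $\ch(G)$ remains a Hodge class. Then $G$ extends to a flat family of sheaves on this deformation (\cite[Theorem 5.1]{BF} and its proof).

\begin{proof}[Proof of Lemma \ref{lesheaf}] Let $\Xi\subset S\times X_0$ be the universal subscheme, which is flat over $S$ and finite over $X_0$. For a coherent sheaf $F$ on $S$, let $F^{[2]}$ be the sheaf obtained by pulling back to $\Xi$ and pushing forward to $X_0$. Let $\Phi:D^b(S)\rightarrow D^b(X_0)$ be the Fourier--Mukai functor with kernel the ideal sheaf of $\Xi$. There is a triangle
\begin{equation}\label{eqtriangle}\Phi(F)\rightarrow R\Gamma(S,F)\otimes\mathcal O_{X_0}\rightarrow F^{[2]}\rightarrow\Phi(F)[1].
\end{equation}
By Addington \cite{addington}, the right adjoint $R$ of $\Phi$ satisfies $R\circ\Phi\cong{\rm Id}\oplus{\rm Id}[-2]$.

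Let $C\subset S$ be a smooth curve of class $l$, hence of genus $m+1$. We take for $F$ a general line bundle of degree $m-1$ on $C$, so that $h^0(F)=0$ and $h^1(F)=1$. By (\ref{eqtriangle}), $G_0:=\Phi(F)[1]$ is a sheaf of rank $1$, which fits in an exact sequence
$$0\rightarrow F^{[2]}\rightarrow G_0\rightarrow\mathcal O_{X_0}\rightarrow0.$$
Let $G=G_0\otimes\mathcal O_{X_0}(-l)$. Adjunction and Serre duality on $S$ give
\begin{equation}\label{eqext}\Ext^2(G,G)\cong\Ext^2_S(F,F)\oplus{\rm Hom}_S(F,F)\cong\C^2.
\end{equation}

We compute the Chern classes of $G$. For $x\in S$, the sheaf $\mathcal O_x^{[2]}$ is the structure sheaf of the surface of subschemes containing $x$, whose class is $v_\delta$. For the line bundle $L$ of class $l$, we have the classical formulas
$$c_1(L^{[2]})=l-\delta,\qquad c_2(L^{[2]})=[C^{[2]}]=\tfrac12l(l-\delta)-mv_\delta .$$
Moreover $\mathcal O_S^{[2]}=\mathcal O_{X_0}\oplus\mathcal O_{X_0}(-\delta)$. As $\chi(F)=-1$, the class of $F$ in topological $K$-theory is $[L]-[\mathcal O_S]-(m+1)[\mathcal O_x]$. It follows that
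$$\ch_1(G_0)=l,\qquad\ch_2(G_0)=-\tfrac12l\delta-v_\delta .$$
After twisting we get
$$\ch_1(G)=0,\qquad \ch_2(G)=-v_\delta-\tfrac12l(l+\delta)=-v_h,$$
so that $c_2(G)=v_h$.

We next show that $(\tau_0,\tau_1)$ is injective. As $G$ has rank $1$ and $H^2(X_0,\mathcal O_{X_0})\neq0$, the trace $\tau_0$ is nonzero. By (\ref{eqext}), its kernel is a line. The class $\bar c$ remains a Hodge class on all deformations, so (\ref{eqBF}) gives
\begin{equation}\label{eqob}\tau_0({\rm ob}(\xi))=0,\qquad\tau_1({\rm ob}(\xi))=\pm\tfrac14\,h\cup(\xi\lrcorner\,h).
\end{equation}
Choose $\xi$ with $\xi\lrcorner\,h\neq0$. The last product is then nonzero, because $\Sym^2H^2(X_0,\C)$ injects in $H^4(X_0,\C)$. So $\tau_1$ does not vanish on ${\rm Ker}\,\tau_0$. This proves the injectivity, and in particular $G$ is semiregular.

It remains to check that $\ch(G)$ stays a Hodge class on the deformations of $(X_0,h)$, which are parameterized by a smooth germ. Only $\ch_3(G)$ requires an argument. If $\xi\lrcorner\,h=0$, then ${\rm ob}(\xi)=0$ by (\ref{eqob}) and the injectivity of $(\tau_0,\tau_1)$. Hence $\xi\lrcorner\,\ch_3(G)=0$ by (\ref{eqBF}). Denoting by $\omega$ the holomorphic $2$-form of $X_0$, we deduce that
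$$\int_{X_0}\ch_3(G)\cup(\xi\lrcorner\,\omega)=0.$$
The classes $\xi\lrcorner\,\omega$ obtained in this way fill $h^\perp\cap H^{1,1}(X_0)$. For type reasons, $\ch_3(G)$ also pairs trivially with $H^{2,0}(X_0)$ and $H^{0,2}(X_0)$. It thus vanishes on $h^\perp$, and so it is a rational multiple of $h^3$. The theorem of Buchweitz and Flenner now applies, which finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{addington} N. Addington. New derived symmetries of some hyperk\"ahler varieties, Algebr. Geom. 3 (2016).
\bibitem{apostolov} A. Apostolov. Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected, Ann. Inst. Fourier 64 (2014).
\bibitem{beauville} A. Beauville. Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983).
\bibitem{BO} O. Benoist, J. C. Ottem. Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero, Comment. Math. Helv. 95 (2020).
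\bibitem{bergman} G. Bergman. The logarithmic limit-set of an algebraic variety, Trans. Amer. Math. Soc. 157 (1971).
\bibitem{BG} R. Bieri, J. Groves. The geometry of the set of characters induced by valuations, J. reine angew. Math. 347 (1984).
\bibitem{BNS} S. Boissi\`ere, M. Nieper-Wi{\ss}kirchen, A. Sarti. Smith theory and irreducible holomorphic symplectic manifolds, J. Topol. 6 (2013).
\bibitem{BF} R.-O. Buchweitz, H. Flenner. A semiregularity map for modules and applications to deformations, Compositio Math. 137 (2003).
\bibitem{dCM} M. de Cataldo, L. Migliorini. The Chow motive of semismall resolutions, Math. Res. Lett. 11 (2004).
\bibitem{CT} J.-L. Colliot-Th\'el\`ene. Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees (with an appendix by O. Gabber), Enseign. Math. 48 (2002).
\bibitem{diaz} H. Diaz. On the unramified cohomology of certain quotient varieties, Math. Z. 296 (2020).
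\bibitem{EGFS} P. Engel, O. de Gaay Fortman, S. Schreieder. Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.
\bibitem{FF} S. Floccari, L. Fu. On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type of dimension divisible by four, arXiv:2610.31740.
\bibitem{FV} S. Floccari, M. Varesco. Algebraic cycles on hyper-K\"ahler varieties of generalized Kummer type, Math. Ann. 391 (2025).
\bibitem{fujiki} A. Fujiki. Closedness of the Douady spaces of compact K\"ahler spaces, Publ. RIMS 14 (1978).
\bibitem{GS} L. G\"ottsche, W. Soergel. Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces, Math. Ann. 296 (1993).
\bibitem{GHS} V. Gritsenko, K. Hulek, G. K. Sankaran. Moduli spaces of irreducible symplectic manifolds, Compositio Math. 146 (2010).
\bibitem{HT} B. Hassett, Yu. Tschinkel. Hodge theory and Lagrangian planes on generalized Kummer fourfolds, Mosc. Math. J. 13 (2013).
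\bibitem{huybrechts} D. Huybrechts. Compact hyperk\"ahler manifolds: basic results, Invent. Math. 135 (1999); erratum, 152 (2003).
\bibitem{KM} S. Kapfer, G. Menet. Integral cohomology of the generalized Kummer fourfold, Algebr. Geom. 5 (2018).
\bibitem{lieberman} D. Lieberman. Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds, Lecture Notes in Math. 670, Springer (1978).
\bibitem{markmansurvey} E. Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in {\it Complex and differential geometry}, Springer Proc. Math. 8 (2011).
\bibitem{markmanBB} E. Markman. The Beauville--Bogomolov class as a characteristic class, J. Algebraic Geom. 29 (2020).
\bibitem{MM} E. Markman, S. Mehrotra. Integral transforms and deformations of $K3$ surfaces, preprint (2015).
\bibitem{MO} G. Mongardi, J. C. Ottem. Curve classes on irreducible holomorphic symplectic varieties, Commun. Contemp. Math. 22 (2020).
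\bibitem{novario} S. Novario. Hodge classes of type $(2,2)$ on Hilbert squares of projective $K3$ surfaces, preprint (2021).
\bibitem{ogrady} K. O'Grady. Modular sheaves on hyperk\"ahler varieties, Algebr. Geom. 9 (2022).
\bibitem{perry} A. Perry. The integral Hodge conjecture for two-dimensional Calabi--Yau categories, Compositio Math. 158 (2022).
\bibitem{shen} M. Shen. Hyperk\"ahler manifolds of Jacobian type, J. reine angew. Math. 712 (2016).
\bibitem{WW} X. Wen, Y. Wen. On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type: the remaining cases, arXiv:2612.01140.
\bibitem{zarhin} Yu. Zarhin. Hodge groups of $K3$ surfaces, J. reine angew. Math. 341 (1983).
\bibitem{zharkov} I. Zharkov. Tropical abelian varieties, Weil classes and the Hodge conjecture, arXiv:2002.02347.
\end{thebibliography}

\end{document}
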